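\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ps}{p_{\mathrm S}(n)}
\newcommand{\G}{\mathcal G}
\newcommand{\Hone}{\mathcal H_1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\Large\bf Symmetry-breaking instability of nodal states for scalar field equations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{12cm}
{\bf Abstract}---We study the standing waves $e^{it}u$ of the nonlinear Schr\"odinger equation whose profile is a sign-changing radial solution of
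$$-\Delta u+u+\eps|u|^{q-1}u=|u|^{p-1}u\quad\text{in }\R^n,$$
where $n\ge2$, $1<q<p$, $p$ is Sobolev subcritical, and $\eps\ge0$. For the pure power, $\eps=0$, we prove that all these waves are linearly and orbitally unstable, with no restriction on $n$, $p$, or the number of nodes. The unstable eigenvalue is real and its eigenfunction is nonradial. For $p\le1+4/n$ the eigenvalue is at least $(p-1)^2/50$. Hence the ground state is the only radial standing wave that can be stable. The proof combines an exact comparison with the ground state, which places an eigenvalue of the elliptic linearization in an explicit interval, with a criterion that needs a single test function. For $\eps>0$ and $n\ge3$ we obtain instability of all nodal states if $p\ge(1+2/n)^2$ or $\eps$ is small, and of all but finitely many nodal classes in the remaining cases.
\end{minipage}
\end{center}

\section{Introduction}

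We consider the nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_t\phi+\Delta\phi-\eps|\phi|^{q-1}\phi+|\phi|^{p-1}\phi=0,\qquad x\in\R^n,
\end{equation}
under the assumptions
\begin{equation}\label{range}
n\ge2,\qquad 1<q<p<\ps,\qquad\eps\ge0,
\end{equation}
where $\ps=(n+2)/(n-2)$ for $n\ge3$ and $p_{\mathrm S}(2)=\infty$. The function $e^{it}u(x)$ solves \eqref{nls} when
\begin{equation}\label{sf}
-\Delta u+u+\eps|u|^{q-1}u=|u|^{p-1}u\quad\text{in }\R^n.
\end{equation}
A \emph{bound state} is a nonzero real solution $u\in H^1(\R^n)$ of \eqref{sf}. A \emph{nodal state} is a radial bound state that changes sign, and its zeros in $(0,\infty)$ are its nodes. The question of this paper is whether the standing wave generated by a nodal state can be stable.

The radial solutions of \eqref{sf} are now well understood. Their existence, with any prescribed number of nodes, is classical \cite{BL,JK,MTW}. Kwong \cite{Kwong} proved that the positive solution $Q$ of the pure-power equation is unique. For $n\ge3$, Tang \cite{Tang} proved uniqueness in each nodal class when $\eps=0$, and Cheng and Wang \cite{CW} obtained uniqueness and radial nondegeneracy for all $\eps>0$. These results concern radial perturbations only, and the nonradial modes are explicitly left aside in \cite{CW}.

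The stability of the pure-power ground state is also classical. The wave $e^{it}Q$ is orbitally stable for $p<1+4/n$ \cite{CL} and unstable for $p\ge1+4/n$ \cite{BC,Weinstein}. For nodal states, linear instability was studied by Jones \cite{Jones} and Grillakis \cite{Grillakis}. In particular, \cite{Grillakis} shows that every real radial solution of the pure-power equation is linearly unstable when $p>1+4/n$. Georgiev and Ohta \cite{GO} proved that linear instability implies orbital instability in every dimension.

The range $p<1+4/n$ is of a different nature. There the ground state is stable, and the eigenvalue count among radial functions produces no unstable mode. Cuccagna \cite{Cuccagna} conjectured, for a class of equations in $\R^3$, that sign-changing standing waves are orbitally unstable. He proved this under spectral hypotheses and a Fermi golden rule condition. For planar vortices, which are complex-valued excited states, Mizumachi \cite{Mizumachi} proved linear instability at large spin, while the computations in \cite{CGNT} suggested that some vortices might be spectrally stable for $p$ near $1$. We know of no published result that settles the stability of the nodal states when $p<1+4/n$.

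We prove that every nodal state of the pure-power equation is unstable, in every dimension $n\ge2$ and for every subcritical exponent. The instability is exponential and breaks the radial symmetry. For $p\le1+4/n$ its rate has a lower bound that depends on neither the dimension nor the number of nodes. We also treat the mixed-power states of \cite{CW} in the ranges listed in Theorem~\ref{thm:mixed}.

The first difficulty is that nodal states satisfy the same integral identities as the stable ground state, so the proof must use a quantity that distinguishes them. We use the derivative of $u/Q$. After multiplication by a power of $Q$, it solves the linearized equation at $u$ with an additional potential $R$ that depends only on $Q$. A maximum principle gives explicit bounds for $R$. These confine an eigenvalue of the linearized operator to an interval that is independent of $u$. Quotients of solutions are a familiar tool in uniqueness proofs, and $R$ is closely related to the weighted Pohozaev functions of Kabeya and Tanaka \cite{KT} and Shioji and Watanabe \cite{SW}.

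The second difficulty is to pass from this eigenvalue to a growing mode, since we do not know which spherical harmonic is unstable. We use a Birman--Schwinger form of the eigenvalue count of \cite{Grillakis,Jones}, which asks for a single test function. Our test function is the eigenfunction just found, multiplied by a transverse plane wave. The resulting expression can be computed in Fourier variables without reference to the potential. This step is in the spirit of commutator bounds for spectral gaps \cite{HS}, and the underlying mechanism resembles the transverse instability of line solitons \cite{ZR}.

Section 2 contains the statements. Section 3 gives the estimates on the ground state, and Section 4 compares a nodal state with it. Section 5 proves the instability criterion, which is verified for the pure power in Section 6 and for mixed powers in Section 7. Appendix A treats the Klein--Gordon equation.

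\section{Main results}

Throughout, \eqref{range} is assumed and
$$\kappa=p-1,\qquad r=|x|.$$
The symbols $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ refer to $L^2(\R^n)$. For a bound state $u$, set
\begin{equation}\label{Lpm}
\begin{aligned}
L_+&=-\Delta+1+\eps q|u|^{q-1}-p|u|^{p-1},\\
L_-&=-\Delta+1+\eps|u|^{q-1}-|u|^{p-1}.
\end{aligned}
\end{equation}
Both operators are self-adjoint with domain $H^2(\R^n)$ and essential spectrum $[1,\infty)$. The linearization of \eqref{nls} at $e^{it}u$ has the solution $e^{it}e^{\lambda t}(v+iw)$, with $\lambda,v,w$ real, exactly when
\begin{equation}\label{eig}
L_-w=\lambda v,\qquad L_+v=-\lambda w.
\end{equation}
We say that $u$ has a \emph{symmetry-breaking mode of rate $\lambda>0$} if \eqref{eig} has a nonzero real solution in $H^2\times H^2$ that is odd in $x_1$.

The wave $e^{it}u$ is \emph{orbitally stable} if all solutions starting sufficiently close to $u$ in $H^1$ are global and stay in a prescribed $H^1$ neighbourhood of $\{e^{i\vartheta}u(\cdot+y)\}$. Otherwise it is \emph{orbitally unstable}. The main theorem of \cite{GO}, which covers sums of two subcritical powers, states that $e^{it}u$ is orbitally unstable whenever the linearization has an eigenvalue with positive real part. A symmetry-breaking mode therefore implies orbital instability.

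\begin{theorem}\label{thm:main}
Let $n\ge2$, $1<p<\ps$ and $\eps=0$. Every nodal state $u$ has a symmetry-breaking mode, and $e^{it}u$ is orbitally unstable. If $p\le1+4/n$, there is such a mode of rate
\begin{equation}\label{rate}
\lambda\ge\frac{(p-1)^2}{50}.
\end{equation}
\end{theorem}

Together with the results on the ground state, this classifies the stable radial waves.

\begin{corollary}\label{cor:class}
Let $\eps=0$ and let $u$ be a radial bound state. Then $e^{it}u$ is orbitally stable if and only if $u=\pm Q$ and $p<1+4/n$.
\end{corollary}

The main ingredient is the following statement on the first nonradial mode. Let $\Hone$ be the closed subspace of $L^2(\R^n)$ formed by the functions $f(r)x_1/r$. When $d:=6-(n-1)\kappa$ is positive, define
\begin{equation}\label{rhos}
\rho_*=\kappa+\frac{\kappa^2}{4},\qquad
\rho^*=\kappa+\frac{(n+2)\kappa^2}{2d}.
\end{equation}

\begin{theorem}\label{thm:window}
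Let $\eps=0$ and $d>0$. For every nodal state, the restriction of $L_+$ to $\Hone$ has an eigenvalue in $[-\rho^*,-\rho_*]$.
\end{theorem}

Our last result concerns the mixed-power states of \cite{CW}.

\begin{theorem}\label{thm:mixed}
Let $n\ge3$ and $1<q<p<\ps$. A nodal state of \eqref{sf} with $k$ nodes has a symmetry-breaking mode, and is therefore orbitally unstable, in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $p\ge(1+2/n)^2$, with arbitrary $\eps\ge0$ and $k\ge1$;
\item[\rm(ii)] $0\le\eps\le E_*$ and $k\ge k_0(n,p,q,E_*)$, where $E_*<\infty$ is arbitrary;
\item[\rm(iii)] $0\le\eps\le\eps_0(n,p,q)$, with arbitrary $k\ge1$, for some $\eps_0>0$.
\end{enumerate}
\end{theorem}

We do not decide the mixed-power cases outside (i)--(iii), and we make no claim about nonradial bound states.

\section{Structure of the ground state}\label{sec:Q}

In this section and the next, $\eps=0$. We use the following standard facts; see \cite[Lemma 5]{PS} and \cite[Section 2]{Tang}. A radial bound state is a classical solution with finitely many nodes, and
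\begin{equation}\label{tail}
\frac{u'(r)}{u(r)}\to-1,\qquad\text{so that}\qquad |u(r)|=e^{-r+o(r)}\quad(r\to\infty).
\end{equation}
The ground state $Q$ is smooth, $Q(0)>1$, and $Q'<0$ on $(0,\infty)$.

\subsection{The comparison potential}

We first introduce the potential $R$ and derive the equations it satisfies. Put
$$a=-\frac{Q'}{Q},\qquad A=\frac ar,\qquad W=Q^{\kappa}.$$
The function $A$ is smooth, even and positive, with $A(0)=(W(0)-1)/n$. Also $a\to1$ at infinity, and
\begin{equation}\label{ric}
a'=a^2-(n-1)A+W-1,\qquad W'=-\kappa aW.
\end{equation}
Define the constants
$$c=\frac{p+3}{2},\qquad m=\frac{(p+1)(n-1)}{c},\qquad
\nu=n-m=\frac{4-(n-2)\kappa}{p+3}.$$
Then $m>0$, $\rho_*=\kappa c/2$, and $\nu>0$ by subcriticality. Set
\begin{equation}\label{defR}
R=c\Bigl(W-1+\frac{p+1}{2}a^2-mA\Bigr),\qquad Y=c\nu A.
\end{equation}
The function $R$ is smooth and even, and $R(r)\to\rho_*$ as $r\to\infty$.

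\begin{lemma}\label{lem:id}
For $r>0$,
\begin{align}
crA'&=R-Y-\rho_*a^2,\label{eqA}\\
rR'&=2ra(R-\rho_*)-m(R-Y),\label{eqR}\\
R''+\Bigl(\frac{n+1}{r}-2a\Bigr)R'
&=2\bigl((2+\nu)A+rA'\bigr)(R-\rho_*)-\nu m\rho_*A^2.\label{eqR2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{ric}, $rA'=a^2-nA+W-1$. Eliminating $W$ by \eqref{defR} gives \eqref{eqA}. Next,
$$
\begin{aligned}
\frac{R'}{c}&=-\kappa aW+(p+1)aa'-mA'\\
&=a\bigl\{2W+(p+1)a^2-cmA-(p+1)\bigr\}-mA'\\
&=a\Bigl\{\frac{2R}{c}-\kappa-\frac{\kappa m}{2}A\Bigr\}-mA'.
\end{aligned}
$$
Thus $rR'=2ra(R-\rho_*)-m(crA'+\rho_*a^2)$, which is \eqref{eqR} by \eqref{eqA}. Differentiation of \eqref{eqR} gives
$$rR''+(1+m-2ra)R'=(4rA+2r^2A')(R-\rho_*)+mY'.$$
By \eqref{eqA} and \eqref{eqR},
$$mY'=\frac{\nu m}{r}(R-Y-\rho_*a^2)=2\nu rA(R-\rho_*)-\nu R'-\nu m\rho_*rA^2.$$
Since $m+\nu=n$, we obtain \eqref{eqR2}.
\end{proof}

\subsection{Two-sided bounds}

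The lower bound for $R$ follows from the monotonicity of $A$. The upper bound follows from \eqref{eqR2} at a maximum point.

\begin{lemma}\label{lem:A}
The function $A$ is nonincreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
Differentiating $rA'=r^2A^2-nA+W-1$ gives
$$(JA')'=JA\,(2A-\kappa W),\qquad J=r^{n+1}Q^2.$$
Suppose that $A'(r_1)>0$, and let $(r_0,r_2)$ be the maximal interval around $r_1$ on which $A'>0$. On this interval $2A-\kappa W$ is increasing. The function $JA'$ vanishes at $r_0$ and is positive at $r_1$. Hence $2A-\kappa W$ is positive somewhere in $(r_0,r_1)$, and therefore on $[r_1,r_2)$. It follows that $JA'$ increases on $[r_1,r_2)$, which forces $r_2=\infty$. This is impossible, because $A>0$ and $A\to0$.
\end{proof}

\begin{proposition}\label{pro:R}
One has $R\ge\rho_*$ on $[0,\infty)$. If $d>0$, then also $R\le\rho^*$.
\end{proposition}

\begin{proof}
By \eqref{eqR},
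$$\bigl(r^mQ^2(R-\rho_*)\bigr)'=mr^{m-1}Q^2(Y-\rho_*).$$
Since $Y$ is nonincreasing, this derivative can change sign only from positive to negative. The function $r^mQ^2(R-\rho_*)$ vanishes at zero and at infinity, so it is nonnegative.

For the upper bound we may assume $\sup R>\rho_*$. The supremum is then attained at some $r_0\in[0,\infty)$, and we evaluate all functions there. The left side of \eqref{eqR2} is nonpositive; if $r_0=0$, it equals $(n+2)R''(0)$. Equation \eqref{eqR} gives, also when $r_0=0$,
\begin{equation}\label{crit}
m(R-Y)=2ra(R-\rho_*)\ge0.
\end{equation}
Multiply \eqref{eqR2} by $c$ and insert \eqref{eqA}. By \eqref{crit}, $2a^2(R-\rho_*)=mA(R-Y)$, and hence
$$
\begin{aligned}
0&\ge\Bigl(\frac{2(2+\nu)}{\nu}Y+2(R-Y)\Bigr)(R-\rho_*)-m\rho_*A(R-Y)-m\rho_*AY\\
&=\Bigl(\frac{4Y}{\nu}+2R\Bigr)(R-\rho_*)-\frac{\kappa m}{2\nu}YR\\
&\ge\frac Y\nu\Bigl\{(4+2\nu)(R-\rho_*)-\frac{\kappa m}{2}R\Bigr\}.
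\end{aligned}
$$
Here we used $\rho_*A=\kappa Y/(2\nu)$ and $R\ge Y>0$. Finally,
$$4+2\nu-\frac{\kappa m}{2}=4+2n-cm=d,\qquad
(4+2\nu)\rho_*=\kappa d+\frac{(n+2)\kappa^2}{2}.$$
Thus $R(r_0)\le\rho^*$.
\end{proof}

\section{Comparison with the ground state}\label{sec:comp}

We now show that every radial bound state other than $\pm Q$ produces a zero mode of $L_++R$. The bounds of Section~\ref{sec:Q} then give Theorem~\ref{thm:window}.

\begin{proposition}\label{pro:zero}
Let $u$ be a radial bound state with $\eps=0$, and let $L_+$ be the linearized operator at $u$. The function
$$\Psi=Q^{1-\kappa/2}\,\partial_{x_1}\Bigl(\frac uQ\Bigr)$$
belongs to $H^2(\R^n)\cap\Hone$ and satisfies
\begin{equation}\label{zero}
(L_++R)\Psi=0.
\end{equation}
\end{proposition}

\begin{proof}
Put $V=|u|^\kappa$ and
$$\varphi=Q\,(u/Q)'=u'+au,\qquad g=(V-W)u.$$
The equation for $u$, the identity $(Vu)'=pVu'$ and \eqref{ric} give
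$$\varphi'=\Bigl(a-\frac{n-1}{r}\Bigr)\varphi-g,\qquad
g'=(pV-W)\varphi-pag.$$
Let $\psi=Q^{-\kappa/2}\varphi$, $\zeta=Q^{-\kappa/2}g$ and $b=(p+1)a/2$. The system becomes
\begin{equation}\label{sys}
\psi'+\frac{n-1}{r}\psi=b\psi-\zeta,\qquad
\zeta'=(pV-W)\psi-b\zeta.
\end{equation}
When the first equation is differentiated, the terms containing $\zeta$ cancel:
$$\psi''+\frac{n-1}{r}\psi'-\frac{n-1}{r^2}\psi
=\Bigl(b'+b^2-\frac{n-1}{r}b+W-pV\Bigr)\psi.$$
By \eqref{ric} and \eqref{defR}, the bracket equals $R+1-pV$. Since $\Psi=\psi(r)x_1/r$, this is \eqref{zero} away from the origin. Near the origin $u$ does not vanish, so $u$ and $\Psi$ are smooth there.

It remains to check the decay. We have $(r^{n-1}Q\varphi)'=-r^{n-1}Qg$, and $r^{n-1}Q\varphi\to0$. Therefore
$$\varphi(r)=\frac{1}{r^{n-1}Q(r)}\int_r^\infty s^{n-1}Q(s)g(s)\dd s.$$
By \eqref{tail}, both $g$ and $\varphi$ are bounded by $e^{-pr+o(r)}$. Hence $\psi$ and $\zeta$ are bounded by $e^{-(p+1)r/2+o(r)}$, and so is $\psi'$, by \eqref{sys}. Thus $\Psi\in H^1$, and \eqref{zero} gives $\Psi\in H^2$.
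\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Since $u$ changes sign, $u/Q$ is not constant and $\Psi\ne0$. Propositions~\ref{pro:R} and~\ref{pro:zero} give
$$\Bigl\|\Bigl(L_++\frac{\rho^*+\rho_*}{2}\Bigr)\Psi\Bigr\|\le\frac{\rho^*-\rho_*}{2}\|\Psi\|.$$
The space $\Hone$ reduces $L_+$. By the spectral theorem, the restriction of $L_+$ to $\Hone$ has spectrum in $[-\rho^*,-\rho_*]$. This interval lies below the essential spectrum, so it contains an eigenvalue.
\end{proof}

\begin{remark}
If $u$ is positive and decreasing, then $u'x_1/r$ is a zero mode whose profile has one sign, so $L_+\ge0$ on $\Hone$. Since $R>0$, equation \eqref{zero} forces $\Psi=0$ and $u=Q$. The argument thus recovers Kwong's theorem, and it does not apply to the stable state.
\end{remark}

\section{A criterion for real eigenvalues}\label{sec:crit}

In this section $\eps\ge0$ is arbitrary and $u$ is a radial bound state. The operators \eqref{Lpm} satisfy
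\begin{equation}\label{pencil}
pL_-=L_++\kappa B,\qquad
B:=-\Delta+1+\eps\frac{p-q}{\kappa}|u|^{q-1}.
\end{equation}
For complex-valued $\psi\in H^2(\R^n)$, define
\begin{equation}\label{defG}
\G(\psi)=\ip{B^{-1}L_+\psi}{L_+\psi}+\kappa\ip{L_+\psi}{\psi}.
\end{equation}
Note that $B^{-1}\le(1-\Delta)^{-1}\le1$.

\begin{proposition}\label{pro:crit}
Suppose that $\psi\in H^2(\R^n)$ is odd in $x_1$ and $\G(\psi)<0$. Then $u$ has a symmetry-breaking mode of rate
$$\lambda\ge\lambda_0:=\frac{2|\G(\psi)|}{\kappa\sqrt p\,\|\psi\|^2}.$$
\end{proposition}

\begin{proof}
We restrict all operators to functions that are odd in $x_1$. For $\lambda>0$ put
$$F_\lambda(s)=\frac{s}{s^2+p\lambda^2},\qquad
T_\lambda=-\kappa B^{1/2}F_\lambda(L_+)B^{1/2}.$$
Both $B$ and $L_+$ have form domain $H^1$. Hence $F_\lambda(L_+)$ is bounded from $H^{-1}$ to $H^1$ and is norm continuous in $\lambda$. Thus $T_\lambda$ is a norm continuous family of bounded self-adjoint operators on $L^2$.

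Let $\Pi$ be the spectral projection of $L_+$ onto $(-\infty,0)$. Then
$$T_\lambda\le-\kappa B^{1/2}F_\lambda(L_+)\Pi B^{1/2}.$$
The right side has finite rank, and its norm tends to zero as $\lambda\to\infty$. It follows that $\mu(\lambda)=\sup\operatorname{spec}T_\lambda$ is continuous, is less than $1$ for large $\lambda$, and is an eigenvalue whenever it is positive.

Take $y=B^{-1/2}L_+\psi$. For all real $s$,
$$-s^2F_\lambda(s)=-s+p\lambda^2F_\lambda(s)\ge-s-\frac{\sqrt p\,\lambda}{2}.$$
Therefore
\begin{equation}\label{test}
\ip{T_\lambda y}{y}-\|y\|^2\ge-\G(\psi)-\frac{\kappa\sqrt p\,\lambda}{2}\|\psi\|^2.
\end{equation}
So $\mu(\lambda)>1$ for $0<\lambda<\lambda_0$, and $\mu(\lambda)=1$ for some $\lambda\ge\lambda_0$.

For this $\lambda$, choose a real $z\ne0$ with $T_\lambda z=z$, and set
$$w=B^{-1/2}z,\qquad v=\kappa\lambda(L_+^2+p\lambda^2)^{-1}Bw.$$
Both functions belong to $H^1$. The eigenvalue equation reads $w=-\kappa F_\lambda(L_+)Bw$, that is, $L_+v=-\lambda w$. Consequently,
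$$\kappa Bw=\lambda^{-1}(L_+^2+p\lambda^2)v=-L_+w+p\lambda v,$$
and \eqref{pencil} gives $L_-w=\lambda v$. These two equations imply $v,w\in H^2$.
\end{proof}

\section{Instability for the pure power}\label{sec:pure}

We now find a function with $\G<0$ for every nodal state of the pure-power equation. For $p\le1+4/n$ it is a modulation of the eigenfunction in Theorem~\ref{thm:window}. For larger $p$ we compare consecutive spherical harmonics.

\subsection{The range $p\le1+4/n$}

In this subsection $\eps=0$, $n\kappa\le4$, and $N=n+2$. In particular $N\ge4$ and $p\le3$. We first isolate the algebraic inequality that makes the test function work.

\begin{lemma}\label{lem:alg}
One has $d>0$, and $h_*:=(\rho^*-\kappa)/p$ satisfies $h_*\le\kappa/p$. Moreover,
$$\Theta(h):=N\kappa^2(1+h)-4h-\bigl(\kappa+(p+1)h\bigr)^2\ge\frac{\kappa^2}{p}
\qquad(0\le h\le h_*).$$
\end{lemma}

\begin{proof}
Put $\tau=4-n\kappa\ge0$ and $\beta=h_*/\kappa=N\kappa/(2pd)$. Then
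\begin{equation}\label{rel}
\begin{gathered}
d=p+1+\tau,\qquad N\kappa=2(p+1)-\tau,\\
pd-2=(p+2)\kappa+p\tau,\qquad
\frac1\beta=p+\frac{3p\tau}{N\kappa}.
\end{gathered}
\end{equation}
In particular $d>0$ and $\beta\le1/p$. The function $\Theta$ is concave and $\Theta(0)=(N-1)\kappa^2$, so it suffices to estimate $\Theta(h_*)$. Using $N=2pd\beta/\kappa$ and \eqref{rel}, we find
$$
\begin{aligned}
\frac{\Theta(h_*)}{\kappa^2\beta}
&=\frac{2(pd-2)}{\kappa}+N\kappa-\frac1\beta-2(p+1)-(p+1)^2\beta\\
&=p+4-(p+1)^2\beta+\frac{\tau}{\kappa}\Bigl(p+1-\frac{3p}{N}\Bigr)\\
&\ge2-\frac1p+\frac{\tau}{\kappa}\Bigl(p+1-\frac{3p}{N}\Bigr)
\ge1+\frac\tau\kappa.
\end{aligned}
$$
Since $d=2+\kappa+\tau$ and $\kappa+\tau=4-(n-1)\kappa\ge4/n$,
$$\frac{\Theta(h_*)}{\kappa^2}\ge\frac{N}{2p}\cdot\frac{\kappa+\tau}{2+\kappa+\tau}
\ge\frac{N}{2p}\cdot\frac{2}{n+2}=\frac1p.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:wave}
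Suppose that $\Phi\in H^2\cap\Hone$ satisfies $L_+\Phi=-\rho\Phi$ with $\kappa\le\rho\le\rho^*$. Put
$$h_0=\frac{\rho-\kappa}{p},\qquad\delta=\frac{\kappa^2}{50p},\qquad h=h_0+\delta,\qquad
\psi=e^{i\sqrt h\,x_2}\Phi.$$
Then $\G(\psi)\le-\kappa^3\|\psi\|^2/53$.
\end{lemma}

\begin{proof}
\emph{The Fourier formula.}
Here $B=1-\Delta$, and
$$L_+\psi=e^{i\sqrt h\,x_2}\bigl(h-\rho-2i\sqrt h\,\partial_{x_2}\bigr)\Phi.$$
For $\xi\in\R^n$ write
$$t=|\xi|^2,\qquad X=2\sqrt h\,\xi_2,\qquad M=1+t+h,\qquad D=\rho-h.$$
Plancherel's theorem gives
\begin{equation}\label{Gamma}
\G(\psi)=\int_{\R^n}\Gamma\,|\widehat\Phi(\xi)|^2\dd\xi,\qquad
\Gamma=\frac{(X-D)^2}{M+X}+\kappa(X-D).
\end{equation}

\emph{Averaging over spheres.}
Since $\Phi\in\Hone$, the function $|\widehat\Phi|^2$ is $\xi_1^2$ times a radial function. Let $\mathbb E$ denote the mean over the sphere $|\xi|^2=t$ with density proportional to $\xi_1^2$. It suffices to prove $\mathbb E\Gamma\le-\kappa^3/53$ for every $t>0$.

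The distribution of $X$ is symmetric, and $X^2\le4th<M^2$. On the unit sphere the usual means of $\xi_1^2$ and $\xi_1^2\xi_2^2$ are $1/n$ and $1/(nN)$, so $\mathbb EX^2=4th/N$. Hence
$$\mathbb E\frac1{M+X}=\frac1M+\mathbb E\frac{X^2}{M(M^2-X^2)}
\le\frac1M+\frac{4th}{NM(M^2-4th)}.$$
Writing $X-D=(M+X)-(M+D)$ in the first term of $\Gamma$, we obtain
$$M\,\mathbb E\Gamma\le D(D-\kappa M)+\frac tN\cdot\frac{4h(M+D)^2}{M^2-4th}.$$
Now $M^2-4th=(1+t-h)^2+4h$ and $M+D=(1+t-h)+(\rho+h)$. By the Cauchy--Schwarz inequality,
$$\frac{4h(M+D)^2}{M^2-4th}\le4h+(\rho+h)^2.$$
The choice of $h$ gives
$$D=\kappa(1+h)-p\delta=\kappa(1+h_0)-\delta,\qquad D-\kappa M=-p\delta-\kappa t.$$
Consequently,
\begin{equation}\label{mean}
M\,\mathbb E\Gamma\le-p\delta D-\frac tN\bigl\{N\kappa D-4h-(\rho+h)^2\bigr\}.
\end{equation}

\emph{The constants.}
Since $\rho+h_0=\kappa+(p+1)h_0$, the expression in braces equals
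$$\Theta(h_0)-\delta\bigl(N\kappa+4+2(\rho+h_0)+\delta\bigr).$$
We have $\kappa\le2$, $N\kappa\le2(p+1)\le8$, $0\le h_0\le h_*\le2/3$, $\rho\le2\kappa\le4$ and $\delta\le2/75$. The last bracket is therefore at most $22$. By Lemma~\ref{lem:alg}, the expression in braces is at least $\kappa^2/(2p)$. Moreover,
$$\frac{\kappa^2}{2pN}\ge\frac{\kappa^3}{4p(p+1)}\ge\frac{\kappa^3}{48},\qquad
p\delta D\ge\frac{\kappa^2}{50}\cdot\frac{24}{25}\kappa(1+h)\ge\frac{\kappa^3}{53}(1+h).$$
Thus the right side of \eqref{mean} is at most $-\kappa^3M/53$.
\end{proof}

\subsection{The range $p>1+4/n$}

We return to general $\eps\ge0$, since the first part of the next lemma is also needed for Theorem~\ref{thm:mixed}.

\begin{lemma}\label{lem:super}
Let $u$ be a nodal state. Suppose that $p\ge(1+2/n)^2$, or that $\eps=0$ and $p>1+4/n$. Then $\G(\psi)<0$ for some $\psi\in H^2(\R^n)$ that is odd in $x_1$.
\end{lemma}

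\begin{proof}
The difference $Z=B-L_-$ is multiplication by a bounded, exponentially decaying radial function. By \eqref{pencil}, $L_+=B-pZ$. If $Z\psi=\theta B\psi$ with $\psi\in H^1$ and $\theta>0$, then $\psi\in H^2$ and
$$\G(\psi)=p(1-p\theta)(1-\theta)\ip{B\psi}{\psi}.$$
Every degree $\ell\ge1$ contains a spherical harmonic that is odd in $x_1$. It therefore suffices to find an eigenvalue $\theta\in(1/p,1)$ in some degree $\ell\ge1$. Suppose that there is none.

For a radial profile $f$, let $\mathfrak b_\ell[f]$ and $\mathfrak z[f]$ be the quadratic forms of $B$ and $Z$ in degree $\ell$. Put
$$I_0=\int_0^\infty f^2r^{n-1}\dd r,\qquad I_2=\int_0^\infty f^2r^{n-3}\dd r,\qquad s_\ell=\ell-1+\frac n2.$$
The angular eigenvalues are $\ell(\ell+n-2)$. Together with Hardy's inequality, this gives
\begin{equation}\label{hardy}
\mathfrak b_\ell[f]\ge I_0+s_\ell^2I_2,\qquad
\mathfrak b_{\ell+1}[f]=\mathfrak b_\ell[f]+(2s_\ell+1)I_2.
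\end{equation}
Let $\theta_\ell=\sup\mathfrak z/\mathfrak b_\ell$. By compactness, $\theta_\ell$ is an eigenvalue whenever it is positive. Since $r^2Z$ is bounded, $\theta_\ell<1$ for large $\ell$.

The function $u'x_1/r$ lies in the kernel of $L_+$, and $u'$ changes sign. Hence zero is not the lowest eigenvalue of $L_+$ on $\Hone$. This means $\theta_1>1/p$, and so $\theta_1\ge1$. Let $\ell$ be the largest index with $\theta_\ell\ge1$. Then $\theta_{\ell+1}\le1/p$. Applying \eqref{hardy} to a maximizer for $\theta_\ell$ gives
$$p<(1+1/s_\ell)^2.$$
For $\ell\ge2$ the right side is at most $(1+2/(n+2))^2<1+4/n$. Hence $\ell=1$ and $p<(1+2/n)^2$. This is a contradiction in the first case of the lemma.

It remains to consider $\eps=0$ and $4/n<\kappa<4(n+1)/n^2$, with $\theta_2\le1/p$. In this range $d>2$, and $d>3$ if $n=2$. From \eqref{rhos} we get $\rho^*<3\kappa$ for $n=2$, and $\rho^*<(1+20/9)\kappa$ for $n\ge3$. In both cases,
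\begin{equation}\label{rhobd}
\rho^*<(n+1)\kappa.
\end{equation}

Let $j$ be the number of negative eigenvalues of $L_+$ on $\Hone$. By Theorem~\ref{thm:window}, the $j$th of them is at least $-\rho^*$. There are exactly $j$ eigenvalues $\theta>1/p$ in degree one, and by assumption they are all at least $1$. In the span of their eigenfunctions choose $f\ne0$ that is $L^2$-orthogonal to the first $j-1$ eigenfunctions of $L_+$ on $\Hone$. Then
$$\mathfrak z[f]\ge\mathfrak b_1[f],\qquad
p\,\mathfrak z[f]\le\mathfrak b_1[f]+\rho^*I_0,\qquad
p\,\mathfrak z[f]\le\mathfrak b_1[f]+(n+1)I_2,$$
where the last inequality follows from $\theta_2\le1/p$. Thus $\kappa\mathfrak b_1[f]\le\rho^*I_0$ and $\kappa\mathfrak b_1[f]\le(n+1)I_2$. By \eqref{hardy} and \eqref{rhobd},
$$1\ge\frac{I_0+n^2I_2/4}{\mathfrak b_1[f]}\ge\frac{\kappa}{\rho^*}+\frac{\kappa n^2}{4(n+1)}>\frac1{n+1}+\frac n{n+1}=1,$$
a contradiction.
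\end{proof}

\subsection{Proof of the instability theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p\le1+4/n$. Theorem~\ref{thm:window} provides an eigenfunction $\Phi\in\Hone$ with $\kappa<\rho_*\le\rho\le\rho^*$. The function $\psi$ of Lemma~\ref{lem:wave} is odd in $x_1$. Proposition~\ref{pro:crit} then gives a symmetry-breaking mode of rate
$$\lambda\ge\frac{2\kappa^2}{53\sqrt p}\ge\frac{2\kappa^2}{53\sqrt3}>\frac{\kappa^2}{50}.$$
For $p>1+4/n$, use Lemma~\ref{lem:super} and Proposition~\ref{pro:crit}. Orbital instability follows from \cite{GO}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
A radial bound state is either nodal or, by \cite{Kwong}, equal to $\pm Q$. The first case is covered by Theorem~\ref{thm:main}, and the second by \cite{CL,BC,Weinstein}.
\end{proof}

\section{The mixed-power equation}\label{sec:mixed}

In this section $n\ge3$. Write
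$$f_\eps(s)=-s-\eps|s|^{q-1}s+|s|^{p-1}s,\qquad F_\eps(s)=\int_0^sf_\eps(t)\dd t,$$
and let $\beta_\eps>1$ be the positive zero of $F_\eps$. We use two results of Cheng and Wang.

First, by \cite[Lemma 3.1]{CW}, the energy $E=u'^2/2+F_\eps(u)$ of a nodal state decreases to zero, $\|u\|_\infty=|u(0)|$, and $|u|>\beta_\eps$ at every critical point. The profile is monotone after its last critical point, which lies beyond the last node.

Second, by \cite[Theorem 2.2]{CW}, a sequence of states with $u(0)>0$, exactly $k$ nodes and bounded coefficients has a uniformly convergent subsequence. Its limit is a $k$-node state for the limiting coefficient.

\subsection{States with many nodes}

When the number of nodes is large, the outermost peak is close to a one-dimensional soliton. Since $\G$ is bounded above by a local expression, this is enough for instability.

\begin{lemma}\label{lem:ring}
Let $u_j$ be nodal states with coefficients $\eps_j\in[0,E_*]$ and with $k_j\to\infty$ nodes. Along a subsequence, each $u_j$ admits a function $\psi_j\in H^2$, odd in $x_1$, with $\G(\psi_j)<0$.
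\end{lemma}

\begin{proof}
We may assume $\eps_j\to\bar\eps$. Let $c_j$ be the last critical point of $u_j$, and let $E_j$ be its energy. Constants below do not depend on $j$.

\emph{The tail energy.}
We have $F_{\eps_j}(s)\ge|s|^{p+1}/(2p+2)-C$. For $r\ge c_j$, monotonicity of the tail gives
$$E_j(r)=\int_r^\infty\frac{n-1}{s}u_j'^2\dd s
\le\frac{n-1}{r}|u_j(r)|\sup_{s\ge r}|u_j'(s)|
\le\frac Cr\bigl(1+E_j(r)\bigr)^{\frac1{p+1}+\frac12}.$$
The exponent is less than one. Hence
\begin{equation}\label{Etail}
E_j(r)\le C/r\qquad\text{for }r\ge\max\{c_j,1\}.
\end{equation}

\emph{The position of the last peak.}
Suppose that $c_j\le r_1$ along a subsequence, with $r_1\ge1$. By \eqref{Etail}, $u_j(r_1)$ and $u_j'(r_1)$ are bounded. The Pohozaev identity
$$\bigl(2r^nE_j+(n-2)r^{n-1}u_ju_j'\bigr)'=r^{n-1}\bigl\{2nF_{\eps_j}(u_j)-(n-2)u_jf_{\eps_j}(u_j)\bigr\}$$
then bounds $\int_0^{r_1}|u_j|^{p+1}r^{n-1}\dd r$, because $2n/(p+1)>n-2$.

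Put $\alpha_j=|u_j(0)|>1$. The equation gives $|u_j'(r)|\le C\alpha_j^pr$. Thus $|u_j|\ge\alpha_j/2$ for $r\le c_0\alpha_j^{-\kappa/2}$, with a fixed $c_0\in(0,1)$. It follows that $\alpha_j^{p+1-n\kappa/2}$ is bounded. The exponent is positive, so $\|u_j\|_\infty$ is bounded. Sturm comparison now bounds the number of zeros in $[0,r_1]$, contrary to $k_j\to\infty$. Therefore $c_j\to\infty$.

\emph{The test function.}
By \eqref{Etail}, $F_{\eps_j}(u_j(c_j))\to0$, so $|u_j(c_j)|\to\beta_{\bar\eps}$. After a change of sign, $u_j(c_j+\cdot)$ converges locally uniformly to the positive even homoclinic solution $S$ of $S''+f_{\bar\eps}(S)=0$. The function $S'$ changes sign and lies in the kernel of $-\partial_s^2-f_{\bar\eps}'(S)$. This operator therefore has a lowest eigenvalue $-\rho_0<0$. Consequently,
$$L=-\Delta-f_{\bar\eps}'(S(x_1))$$
has spectrum $[-\rho_0,\infty)$ in $L^2(\R^n)$. In particular its spectrum meets $(-\kappa,0)$, and there is $\chi\in C_c^\infty(\R^n)$ with
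$$\|L\chi\|^2+\kappa\ip{L\chi}{\chi}<0.$$
After translation by $c_je_1$, the potential of $L_+$ at $u_j$ converges locally uniformly to that of $L$. For large $j$, the same strict inequality therefore holds for $L_+$ and $\chi(\cdot-c_je_1)$, and this function is supported in $\{x_1>0\}$. Let $\psi_j$ be its odd extension. Since $B^{-1}\le1$, we have $\G(\psi_j)<0$.
\end{proof}

\subsection{Proof of the mixed-power theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
By Proposition~\ref{pro:crit}, it suffices in each case to find an odd function with $\G<0$. Case (i) is Lemma~\ref{lem:super}. Case (ii) follows from Lemma~\ref{lem:ring} by contradiction.

Suppose that (iii) fails. Then there are $\eps_j\to0$ and nodal states $u_j$, with $u_j(0)>0$, for which $\G\ge0$ on all odd functions. By Lemma~\ref{lem:ring}, their nodal numbers are bounded. Hence a subsequence converges uniformly to a nodal state $\bar u$ of the pure-power equation. Section~\ref{sec:pure} provides an odd $\psi\in H^2$ with
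$$\ip{(1-\Delta)^{-1}L_+\psi}{L_+\psi}+\kappa\ip{L_+\psi}{\psi}<0$$
for the operator $L_+$ at $\bar u$. The potentials converge uniformly, so this inequality also holds at $u_j$ for large $j$. Since $B^{-1}\le(1-\Delta)^{-1}$, we obtain $\G(\psi)<0$ at $u_j$, a contradiction.
\end{proof}

\appendix
\section{The Klein--Gordon consequence}

The test functions of Section~\ref{sec:pure} also apply to the equation
\begin{equation}\label{kg}
\partial_t^2\phi-\Delta\phi+\phi=|\phi|^{p-1}\phi.
\end{equation}
If $u$ solves \eqref{sf} with $\eps=0$, $|\omega|<1$ and $\sigma=\sqrt{1-\omega^2}$, then $e^{i\omega t}\sigma^{2/\kappa}u(\sigma x)$ is a standing wave of \eqref{kg}.

\begin{proposition}\label{pro:kg}
Let $n\ge2$ and $1<p<\ps$. For every nodal state $u$ and every $|\omega|<1$, the linearization of \eqref{kg} at this standing wave has a real positive eigenvalue with an eigenfunction that is odd in $x_1$.
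\end{proposition}

\begin{proof}
Rescale $t$ and $x$ by $\sigma$, and put $\gamma=2\omega/\sigma$. A perturbation $e^{\lambda t}(v-iw)$ of the profile solves the linearized equation when
\begin{equation}\label{kgeig}
(L_++\lambda^2)v=-\gamma\lambda w,\qquad(L_-+\lambda^2)w=\gamma\lambda v.
\end{equation}
Let $\psi$ be an odd function with $\G(\psi)<0$, as constructed in Section~\ref{sec:pure}. Then $L_+$ has a negative eigenvalue on odd functions. If $\gamma=0$, we take the corresponding eigenfunction as $v$, and $w=0$.

If $\gamma\ne0$, we repeat the proof of Proposition~\ref{pro:crit} with $L_\pm+\lambda^2$, $B+\lambda^2$ and $p\gamma^2\lambda^2$ in place of $L_\pm$, $B$ and $p\lambda^2$. Identity \eqref{pencil} is preserved. For large $\lambda$ the operator $L_++\lambda^2$ is positive, so $T_\lambda\le0$. As $\lambda\downarrow0$, the right side of the analogue of \eqref{test} tends to $-\G(\psi)>0$. Hence $T_\lambda z=z$ for some $\lambda>0$ and $z\ne0$. The functions
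$$w=(B+\lambda^2)^{-1/2}z,\qquad
v=\kappa\gamma\lambda\bigl((L_++\lambda^2)^2+p\gamma^2\lambda^2\bigr)^{-1}(B+\lambda^2)w$$
then solve \eqref{kgeig}.
\end{proof}

\end{document}
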